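\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\la}{\boldsymbol{\lambda}}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Prime zeroes and the $h$-invariant]{Prime zeroes of systems of polynomials \\ with $h$-invariant of order $d^2 2^d$}
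\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the prime solutions of a system of $R$ polynomial equations of degree $d$ whenever Schmidt's $h$-invariant of the system exceeds $20R^3d^22^d$. This is a quantitative form of a conjecture of Cook and Magyar. For one polynomial, the threshold available from earlier work is $16^{d+o(d)}$. The main ingredient is a mean value estimate, with an exponent smaller than $1$, for exponential sums carrying an arbitrary bounded weight on each variable.
\end{abstract}

\maketitle

\section{Introduction}

The Hardy--Littlewood circle method counts the integer zeroes of a system of polynomials once the system is far enough from being degenerate. One expects the same kind of hypothesis to suffice when the variables are required to be prime. There are two classical ways of making the hypothesis precise, one geometric and one arithmetic, and this paper is concerned with the second.

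Let $\bb=(b_1,\ldots,b_R)$ be a system of polynomials of degree $d\geq2$ in $\Z[x_1,\ldots,x_n]$, and let $\bff=(f_1,\ldots,f_R)$ consist of their degree $d$ portions. The \emph{Birch rank} $\mathcal B(\bff)$, which comes from \cite{B}, is the codimension of the set of complex points where the Jacobian matrix of $\bff$ has rank less than $R$. The \emph{$h$-invariant} comes from Schmidt \cite{S}. For a rational form $f$ of degree $d$, it is the least $h=h(f)\geq0$ for which
$$
f=U_1V_1+\cdots+U_hV_h
$$
with rational forms $U_i,V_i$ of positive degree. For a system one puts
$$
h(\bb)=h(\bff)=\min_{\la\in\Q^R\setminus\{\mathbf 0\}}h(\la\cdot\bff).
$$
The gradient of $\sum U_iV_i$ vanishes wherever all the $U_i$ and $V_i$ do, so $\mathcal B(\bff)\leq2h(\bff)$. A lower bound for $h(\bff)$ is therefore the weaker of the two hypotheses.

Cook and Magyar \cite{CM} obtained an asymptotic formula for the prime solutions of $\bb(\bx)=\mathbf 0$ when $\mathcal B(\bff)$ exceeds a constant of tower type in $d$, and they conjectured that $h(\bff)$ could take the place of $\mathcal B(\bff)$. Xiao and Yamagishi \cite{XY} proved this for $R=1$, provided that many of the factors in some shortest decomposition of $f$ are linear. Lampert and Ziegler \cite{LaZ} then settled the conjecture qualitatively by bounding $h$ in terms of $\mathcal B$. Baily and Lampert \cite{BL} sharpened this comparison to
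\begin{equation}\label{BL}
h(f)\leq(2^{d-1}-1)(d-1)^2\binom{d}{\lfloor d/2\rfloor}\mathcal B(f);
\end{equation}
see Chen and Ye \cite{CY} for other fields.

The Birch rank required for one form was reduced to $4^d$ times a polynomial in $d$ by Yamagishi \cite{Y} and by Liu and Zhao \cite{LZ}. The latter authors also treat non-singular systems in $n\geq4^{d+2}d^2R^5$ variables. Together with \eqref{BL}, these results give a threshold of size $16^{d+o(d)}$ for the $h$-invariant of a single form. Recently Diao and Yamagishi \cite{DY} treated non-singular forms of degree $d\geq4$ in $n\geq24d^42^d$ variables. Even an extension of their theorem to singular forms would only give $8^{d+o(d)}$ by way of \eqref{BL}.

Here we work with the $h$-invariant directly. Let $\Lambda$ be the von Mangoldt function, write $\Lambda(\bx)=\Lambda(x_1)\cdots\Lambda(x_n)$ and $[N]=\{1,\ldots,N\}$ for an integer $N\geq2$, and put
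$$
\mathcal M_{\bb}(N)=\sum_{\substack{\bx\in[N]^n\\ \bb(\bx)=\mathbf 0}}\Lambda(\bx),
\qquad
T(\al)=\sum_{\bx\in[N]^n}\Lambda(\bx)\,e(\al\cdot\bb(\bx)),
$$
where $e(t)=e^{2\pi it}$. With $\T=\R/\Z$, we have
\begin{equation}\label{orth}
\mathcal M_{\bb}(N)=\int_{\T^R}T(\al)\,d\al .
\end{equation}
Our threshold is
\begin{equation}\label{defA}
A_{d,R}=2R(R+1)(4R+1)(d-1)^22^d+4R-1\leq20R^3d^22^d .
\end{equation}

\begin{thm}\label{main}
Let $\bb$ be a system of $R$ integral polynomials of degree $d\geq2$ in $n$ variables with $h(\bb)>A_{d,R}$. Then there is a constant $C_{\bb}\geq0$ such that, for every $c>0$,
$$
\mathcal M_{\bb}(N)=C_{\bb}N^{n-dR}+O\left(\frac{N^{n-dR}}{(\log N)^c}\right).
$$
If there is $\sigma_0<1$ such that no Dirichlet $L$-function vanishes in the half-plane $\operatorname{Re}s>\sigma_0$, then the error term is $O(N^{n-dR-\eta})$ for some $\eta>0$.
\end{thm}

The constant $C_{\bb}$ is the usual product of local densities. We show that it is positive if $\bb=\mathbf 0$ has a non-singular solution in $(\Z_p^\times)^n$ for every prime $p$ and $\bff=\mathbf 0$ has a non-singular solution in $(0,1)^n$. A zero-free half-plane with $\sigma_0=7/8$ has been announced in \cite{O}. Only the last sentence of the theorem involves such a hypothesis.

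The case $R=1$ removes the assumption on linear factors from \cite[Theorem 1.1]{XY}, and lowers the threshold $16^{d+o(d)}$ to $O(d^22^d)$.

\begin{cor}\label{one}
Let $b\in\Z[x_1,\ldots,x_n]$ have degree $d\geq2$, and suppose that
$$
h(b)\geq20(d-1)^22^d+4 .
$$
Then $\mathcal M_b(N)=C_bN^{n-d}+O(N^{n-d}(\log N)^{-c})$ for every $c>0$.
\end{cor}

Since $\mathcal B\leq2h$, Theorem \ref{main} also applies whenever $\mathcal B(\bff)>40R^3d^22^d$. This covers the ranges of \cite{LZ} and \cite{DY} quoted above, without assuming non-singularity.

We do not determine the optimal threshold, and we do not expect \eqref{defA} to be close to it. It is at least $dR$, as the forms
$$
f_r=\sum_{i=1}^{dR}(x_i-x_i')\big(y_{r,i}^{d-1}+z_{r,i}^{d-1}\big)\qquad(1\leq r\leq R)
$$
show. Every non-trivial linear combination of them has Birch rank $2dR$, so $h(\bff)=dR$. The solutions with $x_i=x_i'$ for all $i$ already contribute $\gg N^{n-dR}(\log N)^{dR}$.

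The minor arcs are handled by the following estimate, in which the primes play no role. Given functions $\omega_1,\ldots,\omega_n:[N]\to\mathbb C$ bounded in modulus by $1$, let
\begin{equation}\label{defS}
S(\al)=N^{-n}\sum_{\bx\in[N]^n}\omega_1(x_1)\cdots\omega_n(x_n)\,e(\al\cdot\bb(\bx)).
\end{equation}

\begin{thm}\label{mean}
If $h(\bb)>A_{d,R}$, then there is $0<\rho<1$ such that
$$
\int_{\T^R}|S(\al)|^{\rho}\,d\al\ll N^{-dR}(\log N)^{2Rn}.
$$
Both $\rho$ and the implied constant depend only on $\bff$.
\end{thm}

Because $\rho<1$, the exponent in the pointwise bound for $T(\al)$ on the minor arcs has no effect on the threshold. In \cite{LZ} and \cite{DY} the required rank is inversely proportional to this exponent. The idea of applying the Cauchy--Schwarz inequality to successive blocks of variables, so that only differences of frequencies appear, is due to Liu and Zhao \cite{LZ}. A related argument with two blocks is used by Wang \cite{W} for friable variables. The new feature here is that the blocks depend on $\al$. They are chosen so that little cancellation takes place within any one block, and a large values argument then leaves few possibilities for $\al$. No regularization of the kind used in \cite{CM} and \cite{XY} is needed.

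Section \ref{sec h} relates the $h$-invariant to the multilinear equations produced by Weyl differencing. Section \ref{sec cover} contains the large values argument for one block, and Section \ref{sec tech} collects the pointwise estimates. We prove Theorem \ref{mean} and bound the minor arcs in Section \ref{sec minor}, and we treat the major arcs in Section \ref{sec major}.

Throughout, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance to the nearest integer point. The symbol $\E$ denotes an average in which every coordinate runs over $[N]$. We take $N$ to be sufficiently large.

\section{Properties of the $h$-invariant}\label{sec h}

We count $0$ as a form of degree $d$, with $h(0)=0$. For a rational form $f$ of degree $d$ and $0\leq i\leq j\leq n$, put
$$
f^{(i,j]}=f(x_1,\ldots,x_j,0,\ldots,0)-f(x_1,\ldots,x_i,0,\ldots,0).
$$
We regard this as a form in all $n$ variables, and we use the same notation for systems.

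\begin{lem}\label{blocks}
Suppose that $\{0,1,\ldots,n\}$ is partitioned into at most $M$ intervals $\{i_k,\ldots,j_k\}$. Then
$$
\sum_k h\big(f^{(i_k,j_k]}\big)\geq h(f)-M+1 .
$$
\end{lem}

\begin{proof}
By telescoping,
$$
f=\sum_kf^{(i_k,j_k]}+\sum_{k:\,i_k>0}f^{(i_k-1,i_k]} .
$$
The second sum has at most $M-1$ terms. Each is divisible by a variable, and so has $h$-invariant at most $1$. It remains to note that $h$ is subadditive.
\end{proof}

For a real form $f$ of degree $d$, let $\Gamma_f$ be the symmetric $d$-linear form with $\Gamma_f(\bx,\ldots,\bx)=d!\,f(\bx)$. It depends linearly on $f$, and it has integer coefficients if $f$ does. Let $\mathbf e_1,\ldots,\mathbf e_n$ be the standard basis, and put
$$
Z_f=\big\{\bu=(\bu_1,\ldots,\bu_{d-1})\in(\mathbb C^n)^{d-1}:\ \Gamma_f(\bu,\mathbf e_l)=0\ \ (1\leq l\leq n)\big\}.
$$
The next lemma rests on expanding local equations at a smooth point, an idea used by Kazhdan, Lampert and Polishchuk \cite{KLP}. We expand along the diagonal only, which keeps the number of terms linear in $d$. All algebraic sets are given their reduced structure.

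\begin{lem}\label{local}
Let $f$ be a rational form of degree $d$, and let $W\subseteq Z_f$ be an algebraic set defined over $\Q$. Suppose that $W$ has a smooth rational point at which its codimension in $(\mathbb C^n)^{d-1}$ is $g$. Then $h(f)\leq(d-1)g$.
\end{lem}

\begin{proof}
Let $\ba=(\ba_1,\ldots,\ba_{d-1})$ be the point. In the local ring of affine space over $\Q$ at $\ba$, the ideal of $W$ is generated by $g$ polynomials $F_1,\ldots,F_g$, all vanishing at $\ba$. Each $\Gamma_f(\bu,\mathbf e_l)$ vanishes on $W$, so
$$
\Gamma_f(\bu,\mathbf e_l)=\sum_{\nu=1}^gF_\nu(\bu)D_{\nu,l}(\bu),
$$
where the $D_{\nu,l}$ are rational functions over $\Q$ which are regular at $\ba$. Substitute $\bu_i=\ba_i+\bx$ for every $i$, multiply by $x_l$, and sum over $l$. This gives
$$
\Gamma_f(\ba_1+\bx,\ldots,\ba_{d-1}+\bx,\bx)=\sum_{\nu=1}^gU_\nu(\bx)V_\nu(\bx),
$$
where $U_\nu$ comes from $F_\nu$ and $V_\nu$ comes from $\sum_lx_lD_{\nu,l}$. Both are power series over $\Q$ without constant term. Denoting homogeneous parts by superscripts and comparing the parts of degree $d$, we obtain
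$$
d!\,f=\sum_{\nu=1}^g\sum_{k=1}^{d-1}U_\nu^{(k)}V_\nu^{(d-k)}.
$$
This is a sum of $(d-1)g$ products of the required kind.
\end{proof}

Schmidt \cite{S} proved an estimate of the following type with $d!/(\log2)^d$ in place of $d-1$, also by passing to a smooth rational point. We shall need the uniformity in $f$.

\begin{prop}\label{count}
Let $f$ be a rational form of degree $d$ and let $H\geq1$. The number of integer points $\bu\in Z_f$ with $|\bu|\leq H$ is
$$
\ll_{n,d}H^{n(d-1)-h(f)/(d-1)} .
$$
\end{prop}

\begin{proof}
Let $W_0=Z_f$, and let $W_{k+1}$ be the singular locus of $W_k$. These sets are defined over $\Q$. Their dimensions decrease strictly, so $W_k$ is empty for $k>n(d-1)$. The number and the degrees of the irreducible components of a singular locus are bounded in terms of those of the original set and the ambient dimension. This is a standard consequence of the Jacobian criterion and B\'ezout's theorem. Since $W_0$ is defined by $n$ equations of degree $d-1$, the $W_k$ have $O_{n,d}(1)$ components in all, each of degree $O_{n,d}(1)$.

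An integer point of $Z_f$ is a smooth point of some $W_k$. By Lemma \ref{local}, the component of $W_k$ through it has codimension at least $h(f)/(d-1)$. An irreducible affine variety of dimension $s$ and degree $D$ contains at most $D(2H+1)^s$ integer points of norm at most $H$. Summing over the components completes the proof.
\end{proof}

\section{A covering lemma}\label{sec cover}

Fix the weights in \eqref{defS}. For $0\leq i\leq n$ we average over the last $n-i$ variables only, and put
$$
G_i(\al;x_1,\ldots,x_i)=\E_{x_{i+1},\ldots,x_n}\,\omega_{i+1}(x_{i+1})\cdots\omega_n(x_n)\,e(\al\cdot\bb(\bx))
$$
and
$$
\tau_i(\al)=\big(\E_{x_1,\ldots,x_i}|G_i(\al;x_1,\ldots,x_i)|^2\big)^{1/2}.
$$
As $G_{i-1}=\E_{x_i}\omega_i(x_i)G_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{chain}
|S(\al)|=\tau_0(\al)\leq\tau_1(\al)\leq\cdots\leq\tau_n(\al)=1 .
\end{equation}

For a real form $g$ of degree $d$ in $n$ variables, define
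$$
\mathcal U(g)=\sup_{\mathfrak B,\psi}N^{-n}\Big|\sum_{\bx\in\mathfrak B}e(g(\bx)+\psi(\bx))\Big| .
$$
Here $\mathfrak B\subseteq[N]^n$ runs over products of intervals, and $\psi$ runs over real polynomials of degree less than $d$. We have $\mathcal U(0)=1$ and $\mathcal U(-g)=\mathcal U(g)$, and adding an integral form to $g$ does not change $\mathcal U(g)$.

The following lemma is proved by the Hal\'asz--Montgomery method. The size of the covering set depends only on the amount of cancellation between the indices $i$ and $j$.

\begin{lem}\label{cover}
Let $0\leq i\leq j\leq n$, $0<\sigma\leq1$ and $K\geq1$. Let $\mathcal E\subseteq\T^R$ be a set on which $\sigma\leq\tau_i\leq\tau_j\leq K\sigma$. Then there is a set $\mathcal C\subseteq\mathcal E$ with $|\mathcal C|\leq2K^2$ such that for every $\al\in\mathcal E$ there is $\be\in\mathcal C$ with
\begin{equation}\label{close}
\mathcal U\big((\al-\be)\cdot\bff^{(i,j]}\big)\geq2^{-n-1}\sigma^4 .
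\end{equation}
\end{lem}

\begin{proof}
Write $\bx=(\by,\bz,\bw)$, where $\by=(x_1,\ldots,x_i)$ and $\bz=(x_{i+1},\ldots,x_j)$. Put $\bg=\bff^{(i,j]}$, which depends only on $(\by,\bz)$, and let $\omega(\bz)$ be the product of the weights attached to $\bz$. Define
$$
\Psi_{\al}(\bz)=\E_{\by}\,\overline{G_i(\al;\by)}\,G_j(\al;\by,\bz).
$$
Since $G_i=\E_{\bz}\omega(\bz)G_j$, we have
\begin{equation}\label{diag}
\E_{\bz}\,\omega(\bz)\Psi_{\al}(\bz)=\tau_i(\al)^2,
\qquad
\E_{\bz}|\Psi_{\al}(\bz)|^2\leq\tau_i(\al)^2\tau_j(\al)^2,
\end{equation}
where the inequality follows from the Cauchy--Schwarz inequality in $\by$.

We claim that
\begin{equation}\label{offdiag}
\big|\E_{\bz}\Psi_{\al}(\bz)\overline{\Psi_{\be}(\bz)}\big|\leq2^n\,\mathcal U((\al-\be)\cdot\bg).
\end{equation}
For fixed $\bw,\bz',\bw'$, the degree $d$ portion of $\bb(\by,\bz,\bw)-\bb(\by,\bz',\bw')$, as a system of polynomials in $(\by,\bz)$, is $\bg(\by,\bz)$. Hence $\overline{G_i(\al;\by)}G_j(\al;\by,\bz)$ is an average of functions of the shape $\zeta\,e(\al\cdot\bg(\by,\bz)+\psi(\by,\bz))$, where $\zeta$ is a constant with $|\zeta|\leq1$ and $\psi$ is a real polynomial of degree less than $d$. The left side of \eqref{offdiag} is therefore at most
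$$
N^{-i-j}\Big|\sum_{\by,\by',\bz}e\big(\al\cdot\bg(\by,\bz)-\be\cdot\bg(\by',\bz)+\psi(\by,\bz)-\psi'(\by',\bz)\big)\Big|
$$
for some $\psi,\psi'$ of degree less than $d$. Put $\by'=\by+\mathbf t$. There are at most $(2N)^i$ values of $\mathbf t$. For each of them $(\by,\bz)$ runs over a box in $[N]^j$, and the degree $d$ portion of the phase is $(\al-\be)\cdot\bg(\by,\bz)$. The sum over $(\by,\bz)$ is thus at most $N^j\,\mathcal U((\al-\be)\cdot\bg)$ in modulus, and \eqref{offdiag} follows.

Call a finite non-empty set $\mathcal C\subseteq\mathcal E$ \emph{separated} if \eqref{close} fails for all distinct $\al,\be\in\mathcal C$. For such a set let $X=\sum_{\al\in\mathcal C}\tau_i(\al)^2$, so that $X\geq|\mathcal C|\sigma^2$. By \eqref{diag} and \eqref{offdiag},
$$
X^2\leq\E_{\bz}\Big|\sum_{\al\in\mathcal C}\Psi_{\al}(\bz)\Big|^2
\leq K^2\sigma^2X+\tfrac12|\mathcal C|^2\sigma^4
\leq K^2\sigma^2X+\tfrac12X^2 .
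$$
It follows that $X\leq2K^2\sigma^2$, and so $|\mathcal C|\leq2K^2$. If $\mathcal E$ is non-empty, a maximal separated set has the required property, because \eqref{close} holds when $\al=\be$.
\end{proof}

\section{Technical Estimates}\label{sec tech}

We begin with the standard outcome of Weyl differencing and Davenport's shrinking lemma. It is established in \cite[\S2]{B}; see also \cite[\S3]{LZ}, where the power of the logarithm is recorded.

\begin{lem}[Birch]\label{weyl}
Let $g$ be a real form of degree $d$ in $n$ variables and let $1\leq H\leq N$. The number of $\bu\in(\Z^n)^{d-1}$ with
$$
|\bu|\leq H,\qquad\|\Gamma_g(\bu,\mathbf e_l)\|\leq H^{d-1}N^{-d}\quad(1\leq l\leq n)
$$
is $\gg_{n,d}\mathcal U(g)^{2^{d-1}}H^{n(d-1)}(\log N)^{-n}$.
\end{lem}

As in the work of Dietmann \cite{Di} and Schindler \cite{Sc}, we compare this count with the one attached to a single rational combination of the forms.

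\begin{lem}\label{vector}
There is a constant $C_0=C_0(n,d)$ with the following property. Let $\bg$ be a system of $R$ integral forms of degree $d$, and let $\ga\in\T^R$, $\la\in\Q^R$ and $1\leq H\leq N$. Suppose that
$$
\mathcal U(\ga\cdot\bg)^{2^{d-1}}\geq C_0(\log N)^nH^{-h(\la\cdot\bg)/(d-1)} .
$$
Then there is $\bv\in\Z^R$ with
$$
\la\cdot\bv\neq0,\qquad|\bv|\ll_{\bg}H^{d-1},\qquad\|\ga\cdot\bv\|\leq H^{d-1}N^{-d}.
$$
\end{lem}

\begin{proof}
Apply Lemma \ref{weyl} to $\ga\cdot\bg$ and Proposition \ref{count} to $\la\cdot\bg$. If $C_0$ is large enough, one of the tuples $\bu$ supplied by the former lies outside $Z_{\la\cdot\bg}$. Choose $l$ with $\Gamma_{\la\cdot\bg}(\bu,\mathbf e_l)\neq0$, and take $\bv=(\Gamma_{g_r}(\bu,\mathbf e_l))_{1\leq r\leq R}$.
\end{proof}

We also need two classical estimates for sums over primes.

\begin{lem}\label{primes}
Let $\varphi(x)=\xi x^d+\xi_1x^{d-1}+\cdots+\xi_d$ be a real polynomial, where $d\geq2$, and let $(a,q)=1$. The following bounds are uniform in $\varphi$.

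\emph{(i)} \emph{(Hua \cite[Theorem 10]{Hu})} For every $c>0$ there is $c'>0$ such that, if $\xi=a/q$ and $(\log X)^{c'}<q\leq X^d(\log X)^{-c'}$, then
$$
\sum_{p\leq X}e(\varphi(p))\ll_{c,d}X(\log X)^{-c}.
$$

\emph{(ii)} \emph{(Harman \cite[Theorem 1]{Ha})} If $|\xi-a/q|<q^{-2}$ and $\varepsilon>0$, then
$$
\sum_{p\leq X}(\log p)\,e(\varphi(p))\ll_{d,\varepsilon}X^{1+\varepsilon}\big(q^{-1}+X^{-1/2}+qX^{-d}\big)^{4^{1-d}}.
$$
\end{lem}

For $Q\geq1$ we define the \emph{major arcs} and the \emph{minor arcs} by
$$
\mathfrak M(Q)=\bigcup_{q\leq Q}\ \bigcup_{\substack{\ba\bmod q\\(\ba,q)=1}}\{\al\in\T^R:\|\al-\ba/q\|\leq QN^{-d}\},
\qquad
\mathfrak m(Q)=\T^R\setminus\mathfrak M(Q).
$$
A weak pointwise bound on the minor arcs can be extracted from a single monomial, as in \cite{CM} and \cite{LZ}.

\begin{lem}\label{sup}
Suppose that $f_1,\ldots,f_R$ are linearly independent.

\emph{(i)} For every $c>0$ there is $C>0$ such that $T(\al)\ll N^n(\log N)^{-c}$ on $\mathfrak m((\log N)^C)$.

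\emph{(ii)} For every $0<\vartheta<1$ there is $\eta>0$ such that $T(\al)\ll N^{n-\eta}$ on $\mathfrak m(N^\vartheta)$.
\end{lem}

\begin{proof}
Let $Q$ be $(\log N)^C$ or $N^\vartheta$, let $\al\in\mathfrak m(Q)$, and put $Y=Q^{1/(R+1)}$. There are $R$ monomials whose coefficient vectors $\mathbf c_1,\ldots,\mathbf c_R\in\Z^R$ in $\bff$ have determinant $\Delta\neq0$. Dirichlet's theorem gives coprime integers $a_s,q_s$ with
$$
1\leq q_s\leq N^d/Y,\qquad|q_s\,\mathbf c_s\cdot\al-a_s|<YN^{-d}.
$$
If every $q_s$ were at most $Y$, then $q=|\Delta|q_1\cdots q_R$ would satisfy $q\ll Y^R$ and $\|q\al\|\ll Y^RN^{-d}$, by Cramer's rule. This would place $\al$ in $\mathfrak M(Q)$. Hence some monomial $x_{l_1}\cdots x_{l_d}$ has a coefficient $\xi$ in $\al\cdot\bff$ with
\begin{equation}\label{approx}
(a,q)=1,\qquad Y<q\leq N^d/Y,\qquad|\xi-a/q|<\min(q^{-2},N^{-d}).
\end{equation}

Suppose first that this monomial is not a power of one variable, and order the indices so that $l_1\neq l_2$. We apply the Cauchy--Schwarz inequality $d-1$ times, differencing in $x_{l_1},\ldots,x_{l_{d-1}}$ in turn. The first step removes all weights except the one on $x_{l_1}$. That weight does not depend on $x_{l_2}$, so it is removed by the second step, or by the triangle inequality if $d=2$. Summing finally over $x_{l_d}$, we obtain
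$$
\left(\frac{|T(\al)|}{(N\log N)^n}\right)^{2^{d-1}}\ll N^{-d}\sum_{|t_1|,\ldots,|t_{d-1}|<N}\min\big(N,\|D\xi t_1\cdots t_{d-1}\|^{-1}\big)
$$
for an integer $1\leq D\leq d!$. The terms with $t_1\cdots t_{d-1}=0$ contribute $O(N^{-1})$. For the others we use the Cauchy--Schwarz inequality, the mean square bound for the divisor functions, and the estimate
$$
\sum_{1\leq t\leq d!N^{d-1}}\min(N,\|\xi t\|^{-1})\ll N^d\big(q^{-1}+N^{-1}+qN^{-d}\big)\log N
$$
of \cite[Lemma 2.2]{V}. The result is $T(\al)\ll N^n(\log N)^{O_{n,d}(1)}Y^{-2^{-d}}$, which gives both (i) and (ii).

Now suppose that the monomial is $x_l^d$. We fix the other variables and sum over them trivially at the end. The phase is a polynomial in $x_l$ with leading coefficient $\xi$, and proper prime powers contribute $O(N^{1/2})$ to the sum over $x_l$. Part (ii) follows from \eqref{approx} and Lemma \ref{primes}(ii). For (i) we remove the factor $e((\xi-a/q)x_l^d)\log x_l$ by partial summation; its total variation on $[1,N]$ is $O(\log N)$. Partial sums of length $X\leq N(\log N)^{-c-1}$ are estimated trivially. If $C$ is large enough, Lemma \ref{primes}(i) applies to all the longer ones with $c+1$ in place of $c$.
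\end{proof}

\section{Hardy--Littlewood Circle Method: Minor Arcs}\label{sec minor}

The aim of this section is the following estimate.

\begin{prop}\label{minor}
Suppose that $h(\bb)>A_{d,R}$.

\emph{(i)} For every $c>0$ and all sufficiently large $C$,
$$
\int_{\mathfrak m((\log N)^C)}|T(\al)|\,d\al\ll N^{n-dR}(\log N)^{-c}.
$$

\emph{(ii)} For every $0<\vartheta<1$ there is $\eta>0$ such that
$$
\int_{\mathfrak m(N^\vartheta)}|T(\al)|\,d\al\ll N^{n-dR-\eta}.
$$
\end{prop}

We first bound the measure of the set where the sum \eqref{defS} is large. Write $h=h(\bff)$, and put
\begin{equation}\label{param}
M=4R,\qquad\theta=\frac{(M+1)(d-1)2^d}{h-M+1},\qquad\kappa=\frac12+\theta(d-1)R(R+1).
\end{equation}
By \eqref{defA}, the hypothesis $h>A_{d,R}$ gives $\theta>0$ and $\kappa<1$. We show in four steps that
\begin{equation}\label{level}
\meas\{\al\in\T^R:|S(\al)|\geq\delta\}\ll\delta^{-\kappa}N^{-dR}(\log N)^{2Rn}\qquad(0<\delta<1).
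\end{equation}
In these steps the implied constants, and the lower bound for $N$, depend only on $\bff$.

\subsection*{Step 1: Choice of the scale}
Put
$$
H=\big(\delta^{-1}(\log N)^{Mn}\big)^{\theta}\geq1 .
$$
Since $\theta(d-1)R(R+1)<1/2$, it suffices to show that the measure in \eqref{level} is
\begin{equation}\label{goal}
\ll\delta^{-1/2}H^{(d-1)R(R+1)}N^{-dR}.
\end{equation}
If $H>N$ this is trivial, because $(d-1)(R+1)\geq d$. We therefore assume that $H\leq N$.

\subsection*{Step 2: Decomposition of the variables}
Partition $[\delta,1]$ into intervals $I_1,\ldots,I_M$ with $I_k\subseteq[\delta^{k/M},\delta^{(k-1)/M}]$. If $|S(\al)|\geq\delta$, then by \eqref{chain} the sets
$$
P_k=\{0\leq i\leq n:\tau_i(\al)\in I_k\}\qquad(1\leq k\leq M)
$$
are intervals, possibly empty, which partition $\{0,\ldots,n\}$. There are $O(1)$ possibilities for $(P_1,\ldots,P_M)$. We fix one of them, and let $\mathcal E$ be the set of $\al$ with $|S(\al)|\geq\delta$ that give rise to it. It is enough to prove the bound \eqref{goal} for $\mathcal E$.

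For each $k$ with $P_k\neq\emptyset$, write $P_k=\{i_k,\ldots,j_k\}$ and $\bg_k=\bff^{(i_k,j_k]}$. Apply Lemma \ref{cover} to each such pair $(i_k,j_k)$, with $\sigma=\delta^{k/M}$ and $K=\delta^{-1/M}$, and let $\mathcal C$ be the union of the resulting sets. Then
\begin{equation}\label{sizeC}
|\mathcal C|\leq2M\delta^{-2/M}.
\end{equation}
Moreover, for every $\al\in\mathcal E$ and every such $k$ there is $\be\in\mathcal C$ with
\begin{equation}\label{big}
\mathcal U\big((\al-\be)\cdot\bg_k\big)^{2^{d-1}}\gg\delta^{2^{d+1}k/M}.
\end{equation}

\subsection*{Step 3: Linear conditions on $\al$}
Let $\al\in\mathcal E$ and $\la\in\Q^R\setminus\{\mathbf 0\}$. Lemma \ref{blocks} gives $\sum_kh(\la\cdot\bg_k)\geq h-M+1$. As $1+\cdots+M=M(M+1)/2$, there is an index $k$ with $P_k\neq\emptyset$ and
$$
h(\la\cdot\bg_k)\geq\frac{2k(h-M+1)}{M(M+1)}=\frac{(d-1)2^{d+1}k}{M\theta}.
$$
For this $k$ we have
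$$
H^{-h(\la\cdot\bg_k)/(d-1)}\leq\delta^{2^{d+1}k/M}(\log N)^{-2^{d+1}n}.
$$
Choose $\be\in\mathcal C$ as in \eqref{big}. For large $N$ the hypothesis of Lemma \ref{vector} holds with $\bg=\bg_k$ and $\ga=\al-\be$. We obtain $\bv\in\Z^R$ with $\la\cdot\bv\neq0$, $|\bv|\ll H^{d-1}$ and $\|\bv\cdot(\al-\be)\|\leq H^{d-1}N^{-d}$.

We do this $R$ times, each time taking $\la$ orthogonal to the vectors $\bv$ already found. The condition $\la\cdot\bv\neq0$ keeps the new vector outside their span. Thus for each $\al\in\mathcal E$ there are $\be_1,\ldots,\be_R\in\mathcal C$ and linearly independent $\bv_1,\ldots,\bv_R\in\Z^R$, with $|\bv_s|\ll H^{d-1}$, such that
\begin{equation}\label{conds}
\|\bv_s\cdot(\al-\be_s)\|\leq H^{d-1}N^{-d}\qquad(1\leq s\leq R).
\end{equation}

\subsection*{Step 4: The measure of $\mathcal E$}
For linearly independent integer vectors $\bv_s$, the map $\al\mapsto(\bv_s\cdot\al)_{1\leq s\leq R}$ is a surjective endomorphism of $\T^R$, and so preserves measure. Hence each system \eqref{conds} defines a set of measure at most $(2H^{d-1}N^{-d})^R$. There are $O(H^{(d-1)R^2})$ choices for the $\bv_s$. By \eqref{sizeC} there are $O(\delta^{-2R/M})=O(\delta^{-1/2})$ choices for the $\be_s$. Multiplying these three quantities gives \eqref{goal}, and with it \eqref{level}.

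\begin{proof}[Proof of Theorem \ref{mean}]
Take $\rho=(1+\kappa)/2$, so that $\kappa<\rho<1$. By \eqref{level},
$$
\int_{\T^R}|S(\al)|^\rho\,d\al=\rho\int_0^1\delta^{\rho-1}\meas\{|S|\geq\delta\}\,d\delta\ll N^{-dR}(\log N)^{2Rn},
$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
With $\omega_i=\Lambda/\log N$ we have $T(\al)=(N\log N)^nS(\al)$. Theorem \ref{mean} gives
$$
\int_{\mathfrak m(Q)}|T(\al)|\,d\al\ll N^{n-dR}(\log N)^{(2R+1)n}\sup_{\al\in\mathfrak m(Q)}\big(N^{-n}|T(\al)|\big)^{1-\rho}.
$$
The forms $f_r$ are linearly independent because $h(\bff)>0$, and $\mathfrak m(Q)$ shrinks as $Q$ grows. Both parts now follow from Lemma \ref{sup}.
\end{proof}

\section{Hardy--Littlewood Circle Method: Major Arcs}\label{sec major}

We continue to assume that $h(\bb)>A_{d,R}$. Let $\mathbb U_q=(\Z/q\Z)^\times$, let $\phi$ be Euler's function, and put
$$
\widetilde S(\ba,q)=\frac1{\phi(q)^n}\sum_{\mathbf k\in\mathbb U_q^n}e\Big(\frac{\ba\cdot\bb(\mathbf k)}q\Big),
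\qquad
\mathcal I(\be)=\int_{[0,1]^n}e(\be\cdot\bff(\bx))\,d\bx .
$$
Sums over $\ba$ are always taken over the $\ba$ modulo $q$ with $(\ba,q)=1$. We measure the distribution of the primes by
$$
E(N,Q)=1+\max_{q\leq Q}\ \max_{k\bmod q}\ \max_{0\leq X\leq N}\Big|\sum_{\substack{1\leq x\leq X\\x\equiv k\bmod q}}\Lambda(x)-\mathbf 1_{(k,q)=1}\frac X{\phi(q)}\Big| .
$$
If $Q$ is at most a fixed power of $\log N$, the Siegel--Walfisz theorem gives
\begin{equation}\label{SW}
E(N,Q)\ll N(\log N)^{-A}\quad\text{for every }A>0 .
\end{equation}
If no Dirichlet $L$-function vanishes for $\operatorname{Re}s>\sigma_0$, where $1/2\leq\sigma_0<1$, the explicit formula gives
\begin{equation}\label{QRH}
E(N,Q)\ll N^{\sigma_0}(\log N)^2\qquad(Q\leq N).
\end{equation}
For both facts see \cite[Chapters 19--22]{D}.

\begin{lem}\label{arc}
If $q\leq Q$ and $|\be|\leq Q$, then
$$
N^{-n}\,T(\ba/q+\be N^{-d})=\widetilde S(\ba,q)\,\mathcal I(\be)+O\big(Q^2E(N,Q)/N\big).
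$$
\end{lem}

\begin{proof}
Split each variable into residue classes $k$ modulo $q$. One variable at a time, replace summation against $\Lambda$ in the class $k$ by integration over $[0,N]$ against $\mathbf 1_{(k,q)=1}\,dx/\phi(q)$. The function $e(N^{-d}\be\cdot\bb(\bx))$ has first partial derivatives $O(Q/N)$ on $[0,N]^n$, and the other variables have total mass $O(N^{n-1})$. By partial summation, each replacement costs $O(qQE(N,Q)N^{n-1})$. Replacing $\bb$ by $\bff$ in the resulting integral costs $O(QN^{n-1})$, and rescaling gives the lemma.
\end{proof}

\subsection{Singular Series and Singular Integral}
Their convergence can be read off from the minor arc estimate. A similar deduction is made for integer variables in \cite[\S4]{DW}.

\begin{lem}\label{tails}
There is $\eta_0>0$ such that, for $Q\geq1$,
$$
\sum_{q>Q}\sum_{\ba}|\widetilde S(\ba,q)|\ll Q^{-\eta_0},
\qquad
\int_{|\be|>Q}|\mathcal I(\be)|\,d\be\ll Q^{-\eta_0}.
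$$
\end{lem}

\begin{proof}
Fix $C$ for which Proposition \ref{minor}(i) holds with $c=1$. Given a large $Q$, take $N=\lfloor\exp(Q^{1/C})\rfloor$. Then $(\log N)^C\leq Q\ll(\log N)^C$, and so
$$
\int_{\mathfrak m(Q)}|T(\al)|\,d\al\ll N^{n-dR}Q^{-1/C}.
$$
Consider the boxes $\{\ba/q+\be N^{-d}:|\be|\leq1\}$ with $Q<q\leq2Q$ and $(\ba,q)=1$, together with the region $\{\be N^{-d}:Q<|\be|\leq2Q\}$. Distinct rational points with denominators at most $2Q$ are at least $(2Q)^{-2}$ apart, while $N$ exceeds any fixed power of $Q$. These sets are therefore disjoint and lie in $\mathfrak m(Q)$.

On them we apply Lemma \ref{arc} with $2Q$ in place of $Q$. By \eqref{SW}, the error is $O(Q^{-A})$ for every $A$. Since $\widetilde S(\mathbf 0,1)=1$, integration gives
$$
\sum_{Q<q\leq2Q}\sum_{\ba}|\widetilde S(\ba,q)|\int_{|\be|\leq1}|\mathcal I(\be)|\,d\be+\int_{Q<|\be|\leq2Q}|\mathcal I(\be)|\,d\be\ll Q^{-1/C}.
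$$
The integral over $|\be|\leq1$ is a positive constant, as $\mathcal I$ is continuous and $\mathcal I(\mathbf 0)=1$. Summing over dyadic ranges proves the lemma with $\eta_0=1/C$.
\end{proof}

It follows that
$$
\mathfrak S=\sum_{q\geq1}\sum_{\ba}\widetilde S(\ba,q)
\qquad\text{and}\qquad
\mu(\infty)=\int_{\R^R}\mathcal I(\be)\,d\be
$$
converge absolutely. We set $C_{\bb}=\mathfrak S\,\mu(\infty)$.

By the Chinese remainder theorem, the inner sum in $\mathfrak S$ is multiplicative in $q$. Thus $\mathfrak S=\prod_p\mu(p)$, the product being absolutely convergent, where by orthogonality
$$
\mu(p)=\sum_{t\geq0}\sum_{\ba}\widetilde S(\ba,p^t)=\lim_{t\to\infty}\frac{p^{tR}\nu_t(p)}{\phi(p^t)^n}\geq0 .
$$
Here $\nu_t(p)$ counts the solutions of $\bb(\bx)\equiv\mathbf 0\pmod{p^t}$ in $\mathbb U_{p^t}^n$. A non-singular solution in $(\Z_p^\times)^n$ gives $\nu_t(p)\gg_pp^{t(n-R)}$ by Hensel's lemma, and hence $\mu(p)>0$. If this holds for every $p$, then $\mathfrak S>0$.

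The function $\mathcal I$ is the Fourier transform of the image under $\bff$ of Lebesgue measure on $[0,1]^n$. As $\mathcal I$ is integrable, that measure has a continuous density, and
$$
\mu(\infty)=\lim_{\varepsilon\to0}(2\varepsilon)^{-R}\meas\{\bx\in[0,1]^n:|\bff(\bx)|\leq\varepsilon\}\geq0 .
$$
By the implicit function theorem, the limit is positive if $\bff=\mathbf 0$ has a non-singular solution in $(0,1)^n$. This proves the assertions about $C_{\bb}$ made in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
If $2Q^3<N^d$, the boxes making up $\mathfrak M(Q)$ are disjoint, and their total measure is $O(Q^{2R+1}N^{-dR})$. Lemmas \ref{arc} and \ref{tails} give
$$
\int_{\mathfrak M(Q)}T(\al)\,d\al=N^{n-dR}\Big(C_{\bb}+O\big(Q^{-\eta_0}+Q^{2R+3}E(N,Q)/N\big)\Big).
$$
For the first assertion take $Q=(\log N)^C$, with $C$ large in terms of $c$, and combine this formula with \eqref{orth}, \eqref{SW} and Proposition \ref{minor}(i). For the second we may assume that $\sigma_0\geq1/2$. We take $Q=N^{(1-\sigma_0)/(2R+4)}$, and use \eqref{QRH} and Proposition \ref{minor}(ii) instead.
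\end{proof}

Corollary \ref{one} follows because $A_{d,1}=20(d-1)^22^d+3$.

\end{document}
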